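# Proximity Operators of Coupled Information Divergences in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** El Gheche, Chierchia and Pesquet reduced the joint proximity operator of a smooth $\varphi$-divergence to one scalar equation per term. Their result and its later extensions apply term by term only when distinct terms have no unknown in common. We remove this restriction. For a sum of $P$ divergence terms in $N$ unknowns, each term involving at most two of them, we compute the proximity operator in time $(N+P)^{1+o(1)}$, up to a factor polylogarithmic in the accuracy and in the size of the data. The coupling pattern, coefficients and offsets are arbitrary, and no smoothness is needed. The proof is a reduction to polylogarithmically many ordinary minimum-cost flow problems. As a consequence, generalized minimum-cost flows can be computed to high accuracy in almost-linear time. With three unknowns per term, the problem already contains the feasibility problem of general linear programming.

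## 1 Introduction

The $\varphi$-divergences of Csiszár [2] and of Ali and Silvey [3] compare two nonnegative vectors through a sum of terms $\Phi(\upsilon,\xi)=\xi\varphi(\upsilon/\xi)$. In many variational problems both vectors depend on the unknown, and the criterion contains a function $x\mapsto D(Ax+u,Bx+v)$, where $D$ is such a divergence. This paper is about the proximity operator of that composite function.

### 1.1 Uncoupled terms

For a twice differentiable $\varphi$, El Gheche, Chierchia and Pesquet [1, Proposition 3.3] characterized the points where $\operatorname{prox}_{\gamma\Phi}$ has positive components. At these points they expressed it through the minimizer of a strictly convex function of one variable. Combettes and Müller [4] studied perspective functions on Hilbert spaces. Briceño-Arias and Vivar-Vargas [5] obtained a scalar equation for the perspective of any proper lower semicontinuous convex function. Nonlinear scalings are covered in [6], and related Newton methods in [7].

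These results yield the proximity operator of a sum whose terms involve disjoint sets of unknowns. When unknowns are shared, the matrices $A$ and $B$ are handled in [1] by splitting algorithms. The usual worst-case bounds for such algorithms are polynomial in the inverse accuracy or in a condition number.

### 1.2 Coupled terms and network flows

Sums of convex functions of *differences* $x_i-x_j$ are dual to ordinary flow problems [8, 9], for which almost-linear time algorithms exist [10, 11]. As noted in [1], the divergences considered there are not functions of a difference.

Their duals are *generalized* flows, in which an arc may deliver more or less than it receives [13]. For concave gains, Végh [14] gave an algorithm whose cost is roughly quadratic in the number of arcs. For linear gains, on a graph with $N$ nodes and $P$ arcs, interior point methods have given the bounds $P^{3/2}$ [15], $P\sqrt N$ [16] and $P+N^{3/2}$ [17], up to polylogarithmic factors. The last one, due to Jiang, Kapralov, Li and Sidford, is the best that we know of.

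### 1.3 Contributions

Theorem 3.4 computes the proximity operator of $x\mapsto\gamma D(Ax+u,Bx+v)$ to accuracy $\varepsilon$ in time
$$(N+P)^{1+o(1)}\log^{8}(NPW/\varepsilon),$$
where $W$ measures the size of the data. The only structural hypothesis is that each term involves at most two unknowns. The cost is thus almost the same as in the uncoupled case of [1]. Corollary 5.2 gives the same bound for generalized minimum-cost flows, which improves on [17] for sparse graphs.

Several ingredients are borrowed:

- the representation of a divergence as a mixture of hinge functions [18];
- the doubling of variables for inequalities in two unknowns [19];
- iterative refinement [20] and minimization over multiplicative boxes [21];
- lattice comparisons for submodular functions [22].

Ordinary minimum-cost flows were already used as a subroutine for generalized flows in [13], with polynomially many calls. The new step is to make polylogarithmically many calls suffice (Lemmas 3.1 and 3.2).

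### 1.4 Organization

Section 2 states the problem and recalls the flow algorithms that we use. Section 3 proves the main result, and Section 4 applies it to the usual divergences. Section 5 treats epigraphical projections and generalized flows. Section 6 concludes.

### 1.5 Notation

We write $\Gamma_0(\mathbb R^N)$ for the set of proper lower semicontinuous convex functions on $\mathbb R^N$. For such a function $f$, $f^*$ is its conjugate, $\operatorname{rec}f$ its recession function, and $\operatorname{prox}_f(\bar x)$ the minimizer of $f+\frac12\|\cdot-\bar x\|^2$. For a convex function of one variable, $\varphi'$ is the right derivative.

We set $t_+=\max\{t,0\}$, and call the positive part of an affine function a *hinge*. Products, quotients, inequalities, maxima $\vee$ and minima $\wedge$ of vectors are componentwise. The all-ones vector is $\mathbf 1$.

## 2 Problem formulation

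The perspective of $\varphi\in\Gamma_0(\mathbb R)$ is
$$
\Phi(\upsilon,\xi)=
\begin{cases}
\xi\,\varphi(\upsilon/\xi)&\text{if }\xi>0,\\
(\operatorname{rec}\varphi)(\upsilon)&\text{if }\xi=0,\\
+\infty&\text{if }\xi<0.
\end{cases}
$$
The functions of [1] are obtained by taking $\varphi=+\infty$ on $]-\infty,0[$.

**Problem 2.1.** For $e\in\{1,\dots,P\}$, let $\Phi_e$ be the perspective of a nonnegative function $\varphi_e\in\Gamma_0(\mathbb R)$. Let $A,B\in\mathbb R^{P\times N}$ have rows $a_e^\top,b_e^\top$, let $u,v\in\mathbb R^P$, and set
$$p_e(x)=a_e^\top x+u_e,\qquad q_e(x)=b_e^\top x+v_e.$$
Assume that each pair $(p_e,q_e)$ depends on at most two coordinates of $x$. Given $\gamma>0$ and $\bar x\in\mathbb R^N$, compute $\operatorname{prox}_{\gamma F}(\bar x)$, where
$$F(x)=\sum_{e=1}^P\Phi_e\big(p_e(x),q_e(x)\big).$$

Terms with $q_e\equiv1$ represent convex penalties or interval constraints on a linear combination of two unknowns.

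### 2.1 Applications in information theory

The proximity operator computed in [1, Propositions 2.5 and 3.3] corresponds to $N=2P$, $p_e(x)=x_e+u_e$ and $q_e(x)=x_{P+e}+v_e$.

Shared unknowns appear in the rate-distortion criterion of [1, Example 2.3], whose divergence part is $\sum_{j,k}\Phi(p_{jk},r_jq_k)$. They also appear for a Markov chain with rates $Q_{ij}$, in the function
$$\sum_{i<j}\Phi(Q_{ij}x_i,Q_{ji}x_j).\tag{1}$$
With the Jeffreys divergence, (1) is the entropy production. With the Hellinger divergence and a reversible chain, it is the Donsker–Varadhan rate function.

### 2.2 Considered class of divergences

We use a quantitative form of the qualification condition of [1].

**Assumption 2.2.** We are given $W\ge2$ and $\check x\in\mathbb R^N$ such that the entries of $A,B,u,v,\check x$ lie in $[-W,W]$ and, for every $e$,
$$q_e(\check x)\ge 1/W,\qquad \varphi_e\le W\ \text{ on }\ [\check t_e-1/W,\ \check t_e+1/W],$$
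where $\check t_e=p_e(\check x)/q_e(\check x)$.

Only $\log W$ will enter the running time. We charge unit cost for an arithmetic operation, a comparison, an evaluation of $\varphi_e$, and an evaluation of $\varphi_e'$ in the interior of its domain.

A *pencil* is a function
$$x\mapsto\int_J\big(\ell_t(x)\big)_+\,d\mu(t),\qquad \ell_t=\ell+t\tilde\ell,$$
where $J=\,]t^-,t^+]$ is bounded, $\ell$ and $\tilde\ell$ are affine functions of the same two coordinates, and $\mu$ is a finite nonnegative measure. We require the mass and first moment of $\mu$ on any subinterval $]t_1,t_2]$ to be computable in constant time. A pencil can then be evaluated in constant time.

A single hinge is a pencil with a Dirac measure. The measure $\mu=d\varphi'$ also qualifies inside the domain of $\varphi$, because
$$\int_{]t_1,t_2]}d\varphi'=\big[\varphi'\big]_{t_1}^{t_2},\qquad \int_{]t_1,t_2]}t\,d\varphi'(t)=\big[t\varphi'(t)-\varphi(t)\big]_{t_1}^{t_2}.\tag{2}$$

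The *weight* of a pencil is $\int_J\|\nabla\ell_t\|_1\,d\mu$. The weight of an affine function is the $\ell_1$ norm of its gradient, and the weight of a sum is the sum of the weights of its terms. The weight is a Lipschitz constant for the $\ell_\infty$ norm.

### 2.3 Minimum-cost flows

A *tension problem* is a problem of the form
$$\underset{\pi\in\mathbb R^n,\ l\le\pi\le r}{\text{minimize}}\quad c^\top\pi+\sum_{a=1}^m k_a\,(\pi_{i_a}-\pi_{j_a}-d_a)_+,\tag{3}$$
with integer data, $k_a\ge0$ and $l\le0\le r$. We rely on two published results for graphs with $n$ nodes, $m$ arcs and integer data bounded by $V\ge2$.

- An exact minimum-cost flow can be computed in time $(n+m)^{1+o(1)}\log^2V$. This is proved in [10], and deterministically in [11].
- In the absence of negative cycles, single-source shortest paths can be computed exactly in expected time $(n+m)^{1+o(1)}\log V$ [12].

**Proposition 2.3.** *If the data of (3) are bounded by $V\ge 2$, an exact minimizer can be computed in expected time $(n+m)^{1+o(1)}\log^2V$.*

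*Proof.* Take an integer $L>\|c\|_1+\sum_ak_a$. Add a variable $\pi_0$ with coefficient $c_0=-\sum_{i\ge1}c_i$, and replace the bounds by the hinges $L(\pi_i-\pi_0-r_i)_+$ and $L(\pi_0-\pi_i+l_i)_+$. The new objective is unchanged by adding a constant to $\pi$, and its minimizers with $\pi_0=0$ are those of (3).

It is the linear programming dual of a minimum-cost flow problem: arc $a$ goes from $i_a$ to $j_a$ with capacity $k_a$ and cost $d_a$, and node $i$ has net outflow $-c_i$. An optimal dual solution is obtained from an optimal flow by one shortest-path computation in the residual graph [23, Chapter 9]. ∎

## 3 Main result

We call a function on $\mathbb R^n$ *oriented* if it has the form
$$R(z)=c^\top z+\sum_{e=1}^m\int_{J_e}\big(\alpha_e(t)z_{i_e}-\beta_e(t)z_{j_e}-s_e(t)\big)_+\,d\mu_e(t),\tag{4}$$
where each integral is a pencil and $\alpha_e,\beta_e,s_e\ge0$ on $J_e$. Within a term, we write $i,j$ for $i_e,j_e$.

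The first lemma treats functions without offsets $s_e$, when each unknown is confined to within a factor of two.

**Lemma 3.1.** *Let $H$ have the form (4), with all $s_e=0$ and $\|c\|_1+\sum_e\int\alpha_e\,d\mu_e\le1$. Let $w\in\,]0,1]^n$ and $\eta\in\,]0,1/2]$. A point $y\in[w/2,w]$ with*
$$H(y)\le\min_{[w/2,w]}H+\eta$$
*can be computed by solving $O(\log(1/\eta))$ tension problems. Each has $n$ variables, $O(m\log(1/\eta))$ hinges, and data bounded by $((n+m)/\eta)^{O(1)}$.*

No bound on $\beta_e$ is assumed.

*Proof.* Write $H(y)=c^\top y+\sum_eH_e(y_i,y_j)$ and $G_e=\int\alpha_e\,d\mu_e$. Let $H_{\min}$ be the minimum. Given a current point $y\in[w/2,w]$, define
$$Q=\{\delta: y(\mathbf 1+\delta)\in[w/2,w]\}.$$
This is a box containing $0$ and contained in $[-1/2,1]^n$.

*A model in the differences.* Set
$$\psi_e(d)=H_e\big(y_i(1+d),y_j\big)-H_e(y_i,y_j).$$
This function is convex, nondecreasing and $G_e$-Lipschitz on $\mathbb R$, and $\psi_e(0)=0$. For $\delta\in Q$, positive homogeneity gives
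$$H_e\big(y_i(1+\delta_i),y_j(1+\delta_j)\big)=(1+\delta_j)H_e(y_i,y_j)+(1+\delta_j)\,\psi_e\Big(\frac{\delta_i-\delta_j}{1+\delta_j}\Big).$$
Define
$$M(\delta)=\sum_{k=1}^n c_ky_k\delta_k+\sum_e\Big(H_e(y_i,y_j)\,\delta_j+\psi_e(\delta_i-\delta_j)\Big).$$
The map $\lambda\mapsto\lambda\psi_e(d/\lambda)$ is nonincreasing on $]0,+\infty[$, and $1+\delta_j\in[1/2,2]$. Therefore
$$2M(\delta/2)\le H\big(y(\mathbf 1+\delta)\big)-H(y)\le\tfrac12M(2\delta)\qquad(\delta\in Q).\tag{5}$$

*Interpolation.* Let $\tau$ be the power of two in $]\eta/80,\eta/40]$. Let $\tilde\psi_e$ be the piecewise linear interpolant of $\psi_e$ at $0,\pm\tau,\pm2\tau,\pm4\tau,\dots,\pm4$. It is convex, and $\tilde\psi_e\ge\psi_e$ on $[-4,4]$.

If $\tau\le|d|\le4$, there is a knot $d'$ of the same sign as $d$ with $|d|\le|d'|\le2|d|$. Convexity gives
$$\tilde\psi_e(d)\le\frac d{d'}\,\psi_e(d')\le\tfrac12\psi_e(2d).$$
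If $|d|<\tau$, both $\tilde\psi_e(d)$ and $\frac12\psi_e(2d)$ lie between $0$ and $G_ed$, so they differ by at most $G_e\tau$. Replacing each $\psi_e$ by $\tilde\psi_e$ in $M$ thus gives a function $\tilde M$ with
$$M(\pi)\le\tilde M(\pi)\le\tfrac12M(2\pi)+\tau\qquad(\pi\in2Q).\tag{6}$$

*Rounding.* On $2Q$ and up to a constant, $\tilde M$ has the form of the objective in (3). It has $n'=n+O(m\log(1/\eta))$ real coefficients, and its knots lie in $\tau\mathbb Z$. Since $0\le H_e(y_i,y_j)\le G_e$, it is $3$-Lipschitz for the $\ell_\infty$ norm.

Round the bounds of $2Q$ toward zero to multiples of $\tau$. This raises the minimum by at most $3\tau$. Round the coefficients down to multiples of $\tau/(14n')$. Each coefficient multiplies a quantity of modulus at most $7$, so the objective changes by at most $\tau/2$. After scaling, we have a tension problem with data $O(n'/\tau)$. Its solution provides $\hat\pi\in2Q$ with
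$$\tilde M(\hat\pi)\le\min_{2Q}\tilde M+4\tau.$$

*Progress.* Set $y^{\rm new}=y(\mathbf 1+\hat\pi/2)$, and let $\delta^*\in Q$ correspond to a minimizer of $H$. As $\delta^*/4\in2Q$, inequalities (5) and (6) yield
$$
\begin{aligned}
H(y^{\rm new})-H(y)&\le\tfrac12\tilde M(\hat\pi)\le\tfrac12\tilde M(\delta^*/4)+2\tau\\
&\le\tfrac14M(\delta^*/2)+\tfrac52\tau\le\tfrac18\big(H_{\min}-H(y)\big)+\tfrac52\tau.
\end{aligned}
$$
Start from $y=w$, where $H(w)-H_{\min}\le\|c\|_1+\sum_eG_e\le1$. After $k$ steps the gap is at most $(7/8)^k+20\tau$, and $20\tau\le\eta/2$. ∎

For a general oriented function, the offsets destroy homogeneity, and the orders of magnitude of the optimal coordinates are unknown. We address both difficulties by approaching the solution from above. At each stage the offsets are absorbed into the coefficients $\beta_e$, and a slightly larger multiple of them is allowed. A final scaling compensates for this relaxation.

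For $\lambda\in[0,+\infty[^n$, define
$$R(z;\lambda)=c^\top z+\sum_e\int\big(\alpha_ez_i-\beta_ez_j-s_e\lambda_j\big)_+\,d\mu_e,$$
so that $R(z)=R(z;\mathbf 1)$.

> **Algorithm 1**
>
> Set $K=1+\lceil\log_2(1/\eta)\rceil$ and $w^1=\mathbf 1$.
>
> For $k=1,\dots,K-1$, use Lemma 3.1 to find $w^{k+1}$ minimizing
> $$H_k(y)=R\big(y;\,(k+1)\,y/w^k\big)$$
> over $[w^k/2,w^k]$, to within $\eta$.
>
> Return $\hat z=w^K/K$.

**Lemma 3.2.** *Let $R$ be oriented, with weight at most $1$, and let $\eta\in\,]0,1/2]$. Then Algorithm 1 returns $\hat z\in[0,1]^n$ such that*
$$R(\hat z)\le\frac1K\min_{[0,1]^n}R+2\eta.$$

*Proof.* The function $H_k$ has the form (4), with zero offsets and with $\beta_e$ replaced by $\beta_e+(k+1)s_e/w^k_j$. Hence Lemma 3.1 applies. We use three properties.

(a) $R(z;\lambda)$ is convex and positively homogeneous in $(z,\lambda)$.

(b) $R(z;\lambda)$ is nonincreasing in $\lambda$.

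(c) If $(z_j-z'_j)(\lambda_j-\lambda'_j)\ge0$ for every $j$, then
$$R(z\vee z';\lambda\vee\lambda')+R(z\wedge z';\lambda\wedge\lambda')\le R(z;\lambda)+R(z';\lambda').$$

The first two are immediate. For (c), consider one hinge and put
$$a=\alpha_ez_i,\quad a'=\alpha_ez'_i,\quad b=\beta_ez_j+s_e\lambda_j,\quad b'=\beta_ez'_j+s_e\lambda'_j.$$
By the ordering hypothesis, its two arguments on the left are $(a\vee a')-(b\vee b')$ and $(a\wedge a')-(b\wedge b')$. These numbers lie between $a-b$ and $a'-b'$ and have the same sum as they do. Convexity of the positive part proves (c).

Fix a minimizer $z$ of $R$ on $[0,1]^n$. Define
$$z^k=z\wedge w^k,\qquad \lambda^k_j=\begin{cases}k&\text{if }z_j\ge w^k_j,\\1&\text{otherwise,}\end{cases}$$
and
$$X_k=R(w^k;k\mathbf 1),\qquad Y_k=R(z^k;\lambda^k).$$
Then $Y_1=R(z)$ and $X_1-R(z)\le1$. We shall prove that
$$Y_{k+1}\le Y_k+\eta,\qquad X_{k+1}\le\tfrac12(X_k+Y_k)+\eta.\tag{7}$$
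Write $y=w^{k+1}$ and $\Theta(x)=(k+1)x/w^k$. On the box $[w^k/2,w^k]$ we have
$$\mathbf 1\le\tfrac{k+1}2\,\mathbf 1\le\Theta(x)\le(k+1)\mathbf 1.\tag{8}$$

*First inequality.* Set $\lambda'_j=\Theta(z^k)_j$ if $z_j\ge y_j$, and $\lambda'_j=1$ otherwise. If $z_j\ge w^k_j$, then $\lambda'_j=k+1$. In all other cases $\lambda'_j\ge1$, by (8). Thus $\lambda'\ge\lambda^k$.

The pairs $(z^k,\lambda')$ and $(y,\Theta(y))$ satisfy the hypothesis of (c). Indeed, if $z_j\ge y_j$, then $z^k_j\ge y_j$ and $\lambda'_j\ge\Theta(y)_j$. Otherwise, $z^k_j<y_j$ and $\lambda'_j=1\le\Theta(y)_j$. The same two cases show that
$$\lambda'\vee\Theta(y)=\Theta(z^k\vee y),\qquad \lambda'\wedge\Theta(y)\le\lambda^{k+1}.$$
Moreover, $z^k\wedge y=z^{k+1}$. Properties (b) and (c) now give
$$H_k(z^k\vee y)+Y_{k+1}\le Y_k+H_k(y).$$
The point $z^k\vee y$ lies in $[w^k/2,w^k]$, so $H_k(y)\le H_k(z^k\vee y)+\eta$. The first inequality follows.

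*Second inequality.* The midpoint $x=(w^k+z^k)/2$ lies in the same box, and
$$\Theta(x)\ge\tfrac12(k\mathbf 1+\lambda^k).$$
In a coordinate where $z_j\ge w^k_j$, this reads $k+1\ge k$. In the other coordinates it follows from (8). Using (8), (b) and (a), we get
$$X_{k+1}\le H_k(y)\le H_k(x)+\eta\le\tfrac12(X_k+Y_k)+\eta.$$

This proves (7). By induction,
$$Y_k\le R(z)+(k-1)\eta,\qquad X_k\le R(z)+2^{1-k}+k\eta.$$
Finally, $R(\hat z)=X_K/K$ by homogeneity, and $2^{1-K}\le\eta$. ∎

Lemma 3.2 achieves about a fraction $1/K$ of the best possible decrease. Repeating it gives high accuracy.

**Proposition 3.3.** *Let $f$ be the sum of an affine function and $m$ pencils on $\mathbb R^N$, with weight at most $G$. Let $x^0$ be such that $\{f\le f(x^0)\}$ has $\ell_\infty$ diameter at most $U$. For $\varepsilon\in\,]0,1/2]$, a point $x$ with*
$$f(x)\le\min f+\varepsilon GU$$
*can be computed by solving $O(\log^4(1/\varepsilon))$ tension problems. Each has $2N$ variables, $O(m\log(1/\varepsilon))$ hinges, and data bounded by $((N+m)/\varepsilon)^{O(1)}$.*

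*Proof.* By scaling, assume $G=U=1$. Let $x$ satisfy $f(x)\le f(x^0)$. For a displacement $\Delta\in\mathbb R^N$, we use signed indices, with $\Delta_{-i}=-\Delta_i$.

In each pencil, the value $\ell_t(x)$ and the two coefficients of $\ell_t$ are affine in $t$. Split $J$ into at most four half-open intervals on which none of these three quantities changes sign. On the intervals where $\ell_t(x)\ge0$, use the identity $(\ell_t)_+=\ell_t+(-\ell_t)_+$. We obtain
$$f(x+\Delta)-f(x)=g^\top\Delta+\sum_e\int(\alpha_e\Delta_i+\beta_e\Delta_j-s_e)_+\,d\mu_e.$$
There are at most $4m$ pencils, each with fixed signed indices $i,j$ and with $\alpha_e,\beta_e,s_e\ge0$. Moreover, $\|g\|_1\le1$ and $\sum_e\int(\alpha_e+\beta_e)\,d\mu_e\le1$.

Introduce $2N$ independent variables $z_{\pm1},\dots,z_{\pm N}$, and set
$$R(z)=\sum_{k=1}^Ng_k(z_k-z_{-k})+\sum_e\int\Big((\alpha_ez_i-\beta_ez_{-j}-s_e)_++(\beta_ez_j-\alpha_ez_{-i}-s_e)_+\Big)d\mu_e.$$
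This function is oriented and has weight at most $4$. It is related to $f$ in two ways.

First, if $\Delta_i=(z_i-z_{-i})/2$ for all $i$, convexity of the positive part gives
$$f(x+\Delta)-f(x)\le\tfrac12R(z).\tag{9}$$

Second, if $z_i=(\Delta_i)_+$ for all signed indices $i$, then
$$R(z)\le f(x+\Delta)-f(x).\tag{10}$$
To check (10), put $a=\alpha_e\Delta_i$ and $b=\beta_e\Delta_j$. If $a,b\ge0$, the integrand of $R$ is $(a-s_e)_++(b-s_e)_+$, which is at most $(a+b-s_e)_+$. In all other cases it equals $(a+b-s_e)_+$.

A minimizer of $f$ lies within $\ell_\infty$ distance $1$ of $x$. So (10) gives $\min_{[0,1]^{2N}}R\le\min f-f(x)$. Apply Lemma 3.2 to $R/4$ and use (9). We obtain a point $x^{\rm new}$ with
$$f(x^{\rm new})-\min f\le\Big(1-\frac1{2K}\Big)\big(f(x)-\min f\big)+4\eta.$$
Keep the better of $x$ and $x^{\rm new}$, and repeat.

The initial gap is at most $1$. After $\lceil2K\ln(2/\varepsilon)\rceil$ steps it is at most $\varepsilon/2+8K\eta$. Choose $\eta=(\varepsilon/64)^2$. Since $K\le4/\sqrt\eta$, we have $8K\eta\le\varepsilon/2$. There are $O(\log^2(1/\varepsilon))$ steps, each of which calls Lemma 3.1 fewer than $K=O(\log(1/\varepsilon))$ times. ∎

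We now return to divergences, which need not be Lipschitz or finite-valued.

**Theorem 3.4.** *Consider Problem 2.1 under Assumption 2.2. Let $\varepsilon\in\,]0,1]$ and $\Lambda=\log(NPW/\varepsilon)$. Each of the following can be computed in expected time $(N+P)^{1+o(1)}\Lambda^8$:*

1. *a point $x$ with $F(x)\le\min_{[-W,W]^N}F+\varepsilon$;*
2. *for any $\gamma\in\,]0,W]$ and $\bar x\in[-W,W]^N$, a point $x$ with $\|x-\operatorname{prox}_{\gamma F}(\bar x)\|\le\varepsilon$.*

*The algorithm solves $O(\Lambda^4)$ tension problems, each with $O((N+P)\Lambda)$ hinges and integer data of $O(\Lambda)$ bits.*

*Proof.* Call a quantity *polynomial* if it is bounded by $(NPW/\varepsilon)^{O(1)}$. Set
$$V=3W^2,\qquad C=PVW,\qquad \theta=\frac{\varepsilon}{2C},\qquad T=\frac{CW}{\theta}.$$
On $[-W,W]^N$ we have $|p_e|,|q_e|\le V$. In particular, $F(\check x)\le C$.

Let $x^\circ$ minimize $F$ on this cube, and put $x^\theta=(1-\theta)x^\circ+\theta\check x$. Since all terms are nonnegative, each is at most $C$ at $x^\circ$, and
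$$F(x^\theta)\le F(x^\circ)+\varepsilon/2.\tag{11}$$

*Step 1: restricting the ratios.* Assumption 2.2 gives $\Phi_e(p_e(\check x)+r,q_e(\check x))\le C$ for $|r|\le W^{-2}$. By convexity, both $x=\check x$ and $x=x^\theta$ satisfy
$$\theta/W\le q_e(x)\le V,\qquad \Phi_e\big(p_e(x)+r,q_e(x)\big)\le C\quad\text{for }|r|\le\theta W^{-2}.$$
Dividing by $q_e(x)$ shows that the interval of radius $1/T$ centred at $p_e(x)/q_e(x)$ lies in
$$S_e=\{t\in[-T,T]:\varphi_e(t)\le T\}.$$

The set $S_e$ is a closed interval containing $\check t_e$. In $O(\Lambda)$ bisection steps we find $t_e^-<t_e^+$ in $S_e$, each at a distance between $1/(4T)$ and $1/(2T)$ from the corresponding endpoint. Since $0\le\varphi_e\le T$ on $S_e$, we have $|\varphi_e'|\le4T^2$ on $[t_e^-,t_e^+]$.

Let $\Pi$ be the polytope defined by
$$t_e^-q_e-p_e\le0,\qquad p_e-t_e^+q_e\le0,\qquad \pm x_i-2W\le0,$$
and write these inequalities as $h_k(x)\le0$. Then $x^\theta\in\Pi$. Also $h_k(\check x)\le-\sigma$ for every $k$, where $\sigma=1/(2TW)$.

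*Step 2: passing to pencils.* On $\Pi$ we have $q_e\ge0$, and $q_e=0$ forces $p_e=0$. Taylor's formula therefore gives, on $\Pi$,
$$\Phi_e(p_e,q_e)=\varphi_e(t_e^-)\,q_e+\varphi_e'(t_e^-)(p_e-t_e^-q_e)+\int_{]t_e^-,t_e^+]}(p_e-tq_e)_+\,d\varphi_e'(t).$$
Let $F_0$ be the sum of the right-hand sides, which is a convex function on all of $\mathbb R^N$. Define
$$f=F_0+\frac{2C}\sigma\sum_k(h_k)_+.$$
By (2), $f$ is an affine function plus $O(N+P)$ pencils. Its weight is polynomial, and $f=F$ on $\Pi$.

For $x\in\mathbb R^N$, put
$$\nu=\max_k\big(h_k(x)\big)_+,\qquad x'=\frac{\sigma x+\nu\check x}{\sigma+\nu}\in\Pi.$$
Convexity of $F_0$ gives $(\sigma+\nu)F(x')\le\sigma F_0(x)+\nu C$. As $F(x')\ge0$, it follows that
$$F(x')+\nu C/\sigma\le f(x).\tag{12}$$
In particular, $f(x)\le f(\check x)\le C$ implies $\nu\le\sigma$. This sublevel set is therefore contained in $[-3W,3W]^N$.

*Step 3: minimization.* Apply Proposition 3.3 with $x^0=\check x$, $U=6W$ and an inverse polynomial accuracy, so that $f(x)\le\min f+\varepsilon/2$. By (11) and (12),
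$$F(x')\le f(x^\theta)+\varepsilon/2\le F(x^\circ)+\varepsilon.$$
Each of the $O(\Lambda^4)$ tension problems is built in $O((N+P)\Lambda^2)$ operations, with rounding done by bisection. By Proposition 2.3, it is solved in expected time $((N+P)\Lambda)^{1+o(1)}\Lambda^2$. This proves the first assertion.

*Step 4: the proximity operator.* The function $F_1=\gamma F+\frac12\|\cdot-\bar x\|^2$ has the form required in Problem 2.1. Its $N$ extra terms have $\varphi(t)=t^2/2$, $p(x)=x_i-\bar x_i$ and $q\equiv1$. Its minimizer $x^*=\operatorname{prox}_{\gamma F}(\bar x)$ satisfies
$$\tfrac12\|x^*-\bar x\|^2\le F_1(\check x)\le WC+2NW^2.$$
Hence, for a polynomial $W_1$, Assumption 2.2 holds for $F_1$ and $x^*\in[-W_1,W_1]^N$. The first assertion, with accuracy $\varepsilon^2/2$, and strong convexity give
$$\tfrac12\|x-x^*\|^2\le F_1(x)-F_1(x^*)\le\varepsilon^2/2.\qquad∎$$

**Remark 3.5.** Allowing three unknowns per term would cover general linear programming feasibility. Consider minimizing $\|Ex-d\|_1$ over $[0,1]^N$, for an arbitrary sparse matrix $E$. For a row with nonzero entries $c_1,\dots,c_r$ in columns $j_1,\dots,j_r$ and right-hand side $d_i$,
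$$\Big|\sum_{k=1}^rc_kx_{j_k}-d_i\Big|=\min_{y:\ y_0=0,\ y_r=d_i}\ \sum_{k=1}^r|y_k-y_{k-1}-c_kx_{j_k}|.$$
Each summand is a term with $\varphi=|\cdot|$, $q\equiv1$ and at most three unknowns. The bounds on $x$ are terms with one unknown. A single proximity step with a large $\gamma$ gives an approximate minimizer. An extension of Theorem 3.4 to three unknowns would thus solve all sparse linear systems with box constraints, to high accuracy, in almost-linear time.

## 4 Examples

By (2), the moments needed by the algorithm are increments of $\varphi'(t)$ and $t\varphi'(t)-\varphi(t)$. In the notation of [1], these are $\vartheta_-(1/t)$ and $-\vartheta_+(1/t)$. The table lists them for the six divergences treated there and for total variation, which is not differentiable.

| Divergence | $\varphi(t)$, $t>0$ | $\varphi'(t)$ | $t\varphi'(t)-\varphi(t)$ |
|---|---|---|---|
| Kullback–Leibler | $t\ln t-t+1$ | $\ln t$ | $t-1$ |
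| Jeffreys | $(t-1)\ln t$ | $\ln t+1-1/t$ | $\ln t+t-1$ |
| Hellinger | $(\sqrt t-1)^2$ | $1-1/\sqrt t$ | $\sqrt t-1$ |
| Chi square | $(t-1)^2$ | $2(t-1)$ | $t^2-1$ |
| Rényi power sum, $\alpha>1$ | $t^\alpha$ | $\alpha t^{\alpha-1}$ | $(\alpha-1)t^\alpha$ |
| $\mathrm I_\alpha$, $0<\alpha<1$ | $1-\alpha+\alpha t-t^\alpha$ | $\alpha(1-t^{\alpha-1})$ | $(1-\alpha)(t^\alpha-1)$ |
| Total variation | $\lvert t-1\rvert$ | $-1$ if $t<1$, else $1$ | $-1$ if $t<1$, else $1$ |

**Example 4.1.** Fix one of these divergences. On any directed graph with $N$ nodes and $P$ arcs, let
$$F(x)=\sum_{e=(i,j)}\omega_e\Phi(x_i,x_j),\qquad \omega_e\in[0,W].$$
Assumption 2.2 holds with $\check x=\mathbf 1$ and parameter $W\max\{1,\varphi(1/2),\varphi(3/2)\}$. The cost of $\operatorname{prox}_{\gamma F}$ is therefore $(N+P)^{1+o(1)}\Lambda^8$. This bound does not depend on the smallest weight, on the spectral gap of the graph, or on how close the solution is to the boundary of the orthant.

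**Example 4.2.** In (1), suppose that the rates in both directions along each edge lie in $[1/W,W]$. At $\check x=\mathbf 1$, all ratios lie in $[W^{-2},W^2]$. Each fixed function of the table grows at most polynomially in $t$ and $1/t$, so Assumption 2.2 holds with parameter $W^{O(1)}$. The same bound follows for the entropy production and for the Donsker–Varadhan function.

## 5 Connection with epigraphical projections and generalized flows

The projection onto a single epigraph $\operatorname{epi}\varphi^*$ is derived from $\operatorname{prox}_\Phi$ in [1, Proposition 5.1]. Theorem 3.4 extends this to Minkowski sums of such sets.

**Proposition 5.1.** *In Problem 2.1, let $u=v=0$, and suppose that Assumption 2.2 holds. Let $\mathcal C$ be the closure of*
$$\Big\{\sum_e(\upsilon_ea_e-\xi_eb_e):(\upsilon_e,\xi_e)\in\operatorname{epi}\varphi_e^*\Big\}.$$
*The projection of $\bar x\in[-W,W]^N$ onto $\mathcal C$ can be computed to accuracy $\varepsilon$ in expected time $(N+P)^{1+o(1)}\Lambda^8$.*

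*Proof.* By [24, Corollary 13.5.1], $\Phi_e(p,q)$ is the supremum of $\upsilon p-\xi q$ over $(\upsilon,\xi)\in\operatorname{epi}\varphi_e^*$. Thus $F$ is the support function of $\mathcal C$. By Moreau's decomposition, the projection is $\bar x-\operatorname{prox}_F(\bar x)$. ∎

When $a_e$ and $b_e$ are coordinate vectors, $\mathcal C$ is the closed set of node balances of a network in which arc $e$ consumes at least $\varphi_e^*(\upsilon)$ units to deliver $\upsilon$ units. For linear gains we can also recover the flow itself, with arbitrary arc costs.

**Corollary 5.2.** *Let $E\in\mathbb R^{N\times P}$ have at most two nonzero entries per column. Suppose that the linear program*
$$\mathrm{OPT}=\min\{c^\top y: Ey=d,\ 0\le y\le k\}$$
*is feasible and that its data lie in $[-W,W]$, with $W\ge 2$. For $\varepsilon\in\,]0,1]$, one can compute in expected time $(N+P)^{1+o(1)}\Lambda^8$ a vector $y\in[0,k]$ such that*
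$$\|Ey-d\|\le\varepsilon,\qquad c^\top y\le\mathrm{OPT}+\varepsilon.$$
*This includes the generalized minimum-cost flow problem.*

*Proof.* Put $\theta=\varepsilon^2/(20PW^2)$, and let $y^\theta$ minimize
$$c^\top y+\frac\theta2\|y\|^2+\frac1{2\theta}\|Ey-d\|^2$$
over $[0,k]$. Comparing with a solution of the linear program, and using $|c^\top y|\le PW^2$ on this box, we get
$$c^\top y^\theta\le\mathrm{OPT}+\varepsilon/2,\qquad \|Ey^\theta-d\|^2\le5\theta PW^2=\varepsilon^2/4.$$

Define
$$\varphi_e(t)=\max_{0\le s\le k_e}\big(ts-\theta s^2/2\big),\qquad F(x)=\sum_e\varphi_e\big((E^\top x)_e-c_e\big).$$
Each $\varphi_e$ is nonnegative, and $\varphi_e'(t)$ is the projection of $t/\theta$ onto $[0,k_e]$. With $x^*=(d-Ey^\theta)/\theta$, the optimality condition for $y^\theta$ reads
$$y_e^\theta=\varphi_e'\big((E^\top x^*)_e-c_e\big).\tag{13}$$
Hence $x^*+\theta^{-1}\nabla F(x^*)=d/\theta$, that is, $x^*=\operatorname{prox}_{F/\theta}(d/\theta)$.

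Theorem 3.4 applies with $q_e\equiv1$, $\check x=0$ and a polynomial size parameter. The map from $x^*$ to $y^\theta$ given by (13) takes its values in $[0,k]$ and has a polynomial Lipschitz constant. It therefore suffices to compute $x^*$ to inverse polynomial accuracy and apply this map. ∎

## 6 Conclusion

The joint proximity operator of a $\varphi$-divergence remains computable in almost-linear time, with polylogarithmic dependence on the accuracy, when its two-variable terms are coupled arbitrarily. Smoothness of $\varphi$ plays no role.

Two natural strengthenings would have consequences well beyond divergences. Allowing three unknowns per term covers general linear programming feasibility (Remark 3.5). Replacing $(N+P)^{o(1)}$ by a polylogarithmic factor would do the same for high-accuracy minimum-cost flow, by the proof of Corollary 5.2. Conversely, any faster algorithm for (3) speeds up our method.

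The result is a complexity bound. We have not optimized the power of $\Lambda$, and we have not tested the algorithm numerically.
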